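# The computational limits of graphon estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known minimax estimators of a graphon take exponential time. The best general polynomial-time guarantees are those of singular value thresholding (USVT), which were conjectured to be optimal among efficient methods. We give a polynomial-time estimator that refutes this conjecture for block models with more than $\sqrt n$ blocks and for Hölder smoothness below $1/2$. On dense graphs it is minimax optimal beyond about $n^{3/4}$ blocks and for smoothness below $1/3$. We prove that, up to logarithmic factors, no low-degree polynomial beats the better of this estimator and USVT. This holds for every number of blocks, every smoothness and every density above $\log n/n$. For dense block models, we show that the planted clique conjecture implies the matching lower bound for all polynomial-time algorithms.

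## 1. Problem and results

### 1.1 Setting

Let $\Theta\in[0,\rho]^{n\times n}$ be symmetric, where $\rho\in[\log n/n,1]$ is known. We observe the adjacency matrix $A$ of a simple graph, with $A_{ij}\sim\mathrm{Bernoulli}(\Theta_{ij})$ independently for $i<j$. The loss is

$$\ell(\hat\Theta,\Theta)=\frac1{n^2\rho^2}\sum_{i\ne j}(\hat\Theta_{ij}-\Theta_{ij})^2 .$$

The *risk* over a class is the supremum of $\mathbb E\ell$. We study the two standard classes.

- **Block models** $\mathcal B_k$, for $2\le k\le n$. Here $\Theta_{ij}=\rho Q_{z_iz_j}$, with $z\in[k]^n$ and $Q\in[0,1]^{k\times k}$ symmetric.
- **Hölder graphons** $\mathcal H_\alpha$, for $\alpha>0$. Here $\Theta_{ij}=\rho W(\xi_i,\xi_j)$, with $\xi\in[0,1]^n$ arbitrary and $W:[0,1]^2\to[0,1]$ symmetric. With $p=\lceil\alpha\rceil-1$, the derivatives of $W$ of orders $1,\dots,p$ are bounded by $L$, and those of order $p$ are $(\alpha-p)$-Hölder with constant $L$.

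Constants $c,C>0$ depend only on $\alpha$ and $L$, and $n$ is sufficiently large. For matrices, $\|\cdot\|$ is the operator norm.

### 1.2 Previous work

**Minimax rates.** The minimax risk over $\mathcal B_k$ has order $\min\{1,\frac{\log k}{n\rho}+\frac{k^2}{n^2\rho}\}$ [GLZ, KTV]. Over $\mathcal H_\alpha$ with $\rho=1$ it has order $n^{-2\alpha/(\alpha+1)}+\frac{\log n}{n}$ [GLZ].

**Efficient estimators.** Klopp and Verzelen [KV] showed that in cut distance $A$ itself is optimal, so that metric has no computational barrier. For the loss $\ell$, USVT [C] achieves $k/(n\rho)$ over $\mathcal B_k$ [KV, X] and $(n\rho)^{-2\alpha/(2\alpha+1)}$ over $\mathcal H_\alpha$ [X]. These are the best known polynomial-time rates for the two classes. Xu [X] conjectured that they are optimal, and Wu and Xu [WX] list the computational hardness of graphon estimation as an open problem.

Neighborhood smoothing achieves $\sqrt{\log n/n}$ for dense piecewise Lipschitz graphons with large pieces [ZLZ]. Two-sided nearest neighbors [SPD] achieve a Hölder rate similar to ours, assuming a uniform design and noise of constant variance. Constant variance makes distances between rows directly estimable, and it fails for graphs.

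**Lower bounds.** For polynomial estimators of degree $D$ and $\rho=1$, Luo and Gao [LG] proved the lower bounds $\min(k,\sqrt n)/(nD^4)$ and, for $\alpha>1/2$, $n^{-(2\alpha+1)/(2\alpha+2)}/D^4$. For Lipschitz graphons this leaves a gap between $n^{-3/4}$ and $n^{-2/3}$. Their planted partition prior can give the sparse rate $k/(n\rho)$ only when $\rho\gtrsim k^2/n$.

Chin, Mossel, Sohn and Wein [CMSW] removed the factor $D^4$ for $k\le n^{1/2-\varepsilon}$ and left sharp hardness for $k\ge n^{1/2+\varepsilon}$ open. I know of no earlier lower bound for this loss based on the standard planted clique conjecture.

### 1.3 New results

For $t>0$, define

$$\psi_t(\mathcal B_k)=\min\Big\{1,\ \frac{\min(k,t\sqrt n)}{n\rho}+\frac{k^2}{n^2\rho}\Big\},$$

$$\psi_t(\mathcal H_\alpha)=\min\Big\{(n\rho)^{-\frac{2\alpha}{2\alpha+1}},\ \frac{t}{\rho\sqrt n}\Big\}+(n^2\rho)^{-\frac{\alpha}{\alpha+1}} .$$

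Let $\mathcal C$ denote either class, and put $b_k(\Theta)=\min_{B\in\mathcal B_k}\|\Theta-B\|_F^2$.

**Theorem 1 (algorithm).** There is a deterministic polynomial-time estimator, using only $A$ and $\rho$, such that for every $\Theta$, with probability at least $1-C/n$,

$$\|\hat\Theta-\Theta\|_F^2\le C\min_{2\le k\le n}\{b_k(\Theta)+\rho k^2\}+C\rho n^{3/2}\sqrt{\log n}.\tag{1}$$

For each class $\mathcal C$, either this estimator or USVT has risk at most $C\psi_{\sqrt{\log n}}(\mathcal C)$.

**Theorem 2 (low-degree lower bound).** Let $D\ge1$ and $(D+1)^6\le n/2$. Every estimator whose entries are polynomials of degree at most $D$ in $A$ has risk at least $c\,\psi_{D^{-3}}(\mathcal C)$. For $\mathcal H_\alpha$, this holds even when the $\xi_i$ are i.i.d. uniform.

In particular, at every density considered, degree-$D$ estimators cannot beat USVT by more than a constant factor when $k\le\sqrt n/D^3$. The same holds when $\alpha>1/2$ and $D\le n^{(2\alpha-1)/(12\alpha+6)}$.

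The *planted clique conjecture* states that for every sequence $K=o(\sqrt N)$, no randomized polynomial-time test, given $K$, distinguishes $G(N,1/2)$ from $G(N,1/2)$ with a random planted $K$-clique with error probabilities tending to zero.

**Theorem 3 (all efficient algorithms).** Assume the planted clique conjecture and let $\rho=1$.

(a) For any polynomial-time computable sequence $2\le k_n\le n$, no randomized polynomial-time estimator has risk $o(\psi_1(\mathcal B_{k_n}))$ over $\mathcal B_{k_n}$.

(b) For any $\delta>0$, no such estimator has risk $O(n^{-\frac{2\alpha+1}{2\alpha+2}-\delta})$ over $\mathcal H_\alpha$. Hence the minimax rate is unattainable in polynomial time when $\alpha>1/2$.

For dense graphs, ignoring logarithms, Theorems 1 and 2 give three phases.

| Blocks | Rate | Smoothness | Rate | Attained by |
|---|---|---|---|---|
| $k\le n^{1/2}$ | $k/n$ | $\alpha\ge\frac12$ | $n^{-2\alpha/(2\alpha+1)}$ | USVT |
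| $n^{1/2}\le k\le n^{3/4}$ | $n^{-1/2}$ | $\frac13\le\alpha\le\frac12$ | $n^{-1/2}$ | new estimator |
| $k\ge n^{3/4}$ | $k^2/n^2$ | $\alpha\le\frac13$ | $n^{-2\alpha/(\alpha+1)}$ | new estimator (minimax) |

**Scope.** Theorems 1 and 2 are unconditional. A low-degree bound is evidence of hardness for general algorithms, but does not imply it [M]. The sharp Hölder and sparse lower bounds are proved only in the low-degree model. For dense block models, Theorems 1 and 3(a) match up to constants when $k\le\sqrt n$ or $k\ge n^{3/4}(\log n)^{1/4}$, and up to $\sqrt{\log n}$ in between.

## 2. Proof of Theorem 1

Let $\theta_i$ be the rows of $\Theta$, and let $G_{ij}=\langle\theta_i,\theta_j\rangle$. We want to average $A$ over vertices with nearby rows. The matrix $A^2$ estimates $G$ off the diagonal, but distances also involve $G_{ii}$, which $(A^2)_{ii}$ does not estimate. However, the diagonal terms cancel when we compare the total squared lengths of two matchings of the same vertices. We therefore find a short matching first and use it to estimate the diagonal.

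### 2.1 The estimator

Let $s=\lceil n^{1/4}\rceil$. Let $\mathcal P$ be the set of doubly stochastic $n\times n$ matrices with entries in $s^{-1}\mathbb Z$. Then $|\mathcal P|\le n^{ns}$.

1. Find a matching $M$ of $[n]$ with $\lfloor n/2\rfloor$ pairs that maximizes $\sum_{\{i,j\}\in M}(A^2)_{ij}$.
2. Set $\hat G_{ij}=(A^2)_{ij}$ for $i\ne j$, and $\hat G_{ii}=2\sum_{\{l,l'\}\in M}A_{il}A_{il'}$.
3. For $m=1,\dots,2n$, find $P_m\in\mathcal P$ maximizing $\langle P,\hat G\rangle-\rho m\|P\|_F^2$.
4. Among the $P_m$, let $\hat P$ maximize $\langle P,\hat G\rangle-\rho\|P\|_F^4$. Output $\hat\Theta_{ij}=\min\{(\hat PA\hat P^\top)_{ij},\rho\}$.

Step 1 is weighted matching. In Step 3, $sP$ is an integral transportation plan with separable convex costs. Replacing each arc by $s$ unit arcs carrying the incremental costs gives a minimum-cost flow problem. So the estimator runs in polynomial time.

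Put $\nu=\rho n^{3/2}\sqrt{\log n}$. If $\rho<\sqrt{\log n/n}$, then $\nu>n^2\rho^2$ and (1) is trivial. We therefore assume $\rho\ge\sqrt{\log n/n}$, which gives $\nu\ge n\log n$.

### 2.2 Concentration

Write $E=A-\mathbb EA$ and

$$u_i=\sum_{\{l,l'\}\in M}(\Theta_{il}-\Theta_{il'})^2\ge0 .$$

**Lemma 1.** With probability at least $1-C/n$, the following hold.

(a) $|\hat G_{ij}-G_{ij}|\le C\nu/n$ for all $i\ne j$.

(b) $\sum_i|\hat G_{ii}-(G_{ii}-u_i)|\le C\nu$.

(c) $\sum_{i,j}\min\{(PEP^\top)_{ij}^2,\rho^2\}\le C(\rho\|P\|_F^4+\nu)$ for all $P\in\mathcal P$.

*Proof.* (a) The variable $(A^2)_{ij}$ is a sum of independent Bernoulli variables. Its mean is at most $n\rho^2$ and is within $2\rho^2$ of $G_{ij}$. Apply Bernstein's inequality and a union bound.

(b) We prove the bound for all matchings simultaneously. Fix $M$ and $\sigma\in\{\pm1\}^n$. Then $|\mathbb E\hat G_{ii}-(G_{ii}-u_i)|\le3\rho^2$.

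Partition $[n]$ into cells: the pairs of $M$ and at most one singleton. In $\sum_i\sigma_i\hat G_{ii}$, group the terms $2\sigma_iA_{il}A_{il'}$ by the unordered pair consisting of the cell of $i$ and the cell $\{l,l'\}$. Terms for which these cells coincide vanish. Different groups use disjoint edges, so they are independent. Each group has at most four terms, so its sum is bounded by $8$ in absolute value and has second moment at most $64\rho^2$.

By Bernstein's inequality, $\sum_i\sigma_i(\hat G_{ii}-\mathbb E\hat G_{ii})\le C(n\rho\sqrt x+x)$ with probability at least $1-e^{-x}$. Take $x=3n\log n$ and a union bound over the at most $n^n2^n$ pairs $(M,\sigma)$.

(c) We use Talagrand's inequality in the following form [KR]. Let $Z$ be a supremum of sums $\sum_e w_eE_e$, where the $E_e$ are independent and centered. Suppose every term is bounded by $h$ in absolute value and every sum has variance at most $v$. Then $Z\le2\mathbb EZ+C(\sqrt{vx}+hx)$ with probability at least $1-e^{-x}$.

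Fix $P$ and $r>0$, and let

$$Z=\sup\{\langle E,P^\top BP\rangle:\ \|B\|_F\le r,\ \max_{i,j}|B_{ij}|\le\rho\}.$$

Since $P$ is doubly stochastic, $P^\top BP$ satisfies the same two constraints as $B$. So we may take $h=2\rho$ and $v=2\rho r^2$. Also $\mathrm{Var}\,(PEP^\top)_{ij}\le2\rho\|P_{i\cdot}\|^2\|P_{j\cdot}\|^2$, which gives

$$\mathbb EZ\le r\,\mathbb E\|PEP^\top\|_F\le r\sqrt{2\rho}\,\|P\|_F^2 .$$

Take $x=2ns\log n$ and $r^2=C_1\rho(\|P\|_F^4+x)$, with $C_1$ large. Then $Z\le r^2$ with probability at least $1-n^{-2ns}$.

Let $Y$ be $PEP^\top$ clipped entrywise to $[-\rho,\rho]$. If $\|Y\|_F>r$, then $B=rY/\|Y\|_F$ is admissible and gives $Z\ge r\|Y\|_F>r^2$. Hence $Z\le r^2$ implies $\|Y\|_F\le r$. A union bound over $\mathcal P$ and the inequality $\rho x\le C\nu$ finish the proof. ∎

For the rest of the proof of (1), we work on this event. Fix $k$, and let $B\in\mathcal B_k$, with labels $z$, attain $b=b_k(\Theta)$. Put $\beta_i=\|\theta_i-B_{i\cdot}\|^2$. Then $\sum_i\beta_i=b$, and

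$$z_i=z_j\quad\Longrightarrow\quad\|\theta_i-\theta_j\|^2\le2\beta_i+2\beta_j.\tag{2}$$

### 2.3 The bias of the diagonal

**Lemma 2.** If $w\in[0,1]^n$ and $\sum_iw_i\le k$, then $\sum_iw_iu_i\le2b+k^2\rho^2+C\nu$.

*Proof.* View each pair $\{i,j\}\in M$ as an edge $z_iz_j$ of a multigraph on $[k]$. Repeatedly remove cycles, including loops and double edges, until a forest $M_0$ remains. Then $|M_0|<k$.

The removed pairs $M_1=M\setminus M_0$ cover an even number of vertices in each class. These vertices can therefore be rematched within classes, by a matching $M'$. By optimality of $M$, we have $\sum_{M_1}\hat G_{ij}\ge\sum_{M'}\hat G_{ij}$. Since $M_1$ and $M'$ cover the same vertices, Lemma 1(a) gives

$$\sum_{M_1}\|\theta_i-\theta_j\|^2-\sum_{M'}\|\theta_i-\theta_j\|^2=2\sum_{M'}G_{ij}-2\sum_{M_1}G_{ij}\le C\nu .$$

By (2), it follows that $\sum_{M_1}\|\theta_i-\theta_j\|^2\le2b+C\nu$.

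Now write $\sum_iw_iu_i=\sum_{\{l,l'\}\in M}\sum_iw_i(\Theta_{il}-\Theta_{il'})^2$. By symmetry of $\Theta$, a pair in $M_1$ contributes at most $\|\theta_l-\theta_{l'}\|^2$. A pair in $M_0$ contributes at most $k\rho^2$. ∎

### 2.4 The oracle inequality

For $P\in\mathcal P$, define

$$\mathcal E(P)=\tfrac12\sum_{i,j}P_{ij}\|\theta_i-\theta_j\|^2=\operatorname{tr}G-\langle P,G\rangle,\qquad \hat{\mathcal E}(P)=\operatorname{tr}G-\langle P,\hat G\rangle .$$

Lemma 1(a) and (b) give, uniformly in $P$,

$$\Big|\hat{\mathcal E}(P)-\mathcal E(P)-\sum_iP_{ii}u_i\Big|\le C\nu .\tag{3}$$

In particular, $\hat{\mathcal E}(P)\ge\mathcal E(P)-C\nu\ge-C\nu$.

**A comparison matrix.** Let $\Pi$ be a permutation matrix that acts as a single cycle on each class of $z$. Set $P^*=s^{-1}\sum_{j=1}^s\Pi^j\in\mathcal P$. On a class of size $g$, its entries are at most $1/g+1/s$, and its diagonal entries equal $\lfloor s/g\rfloor/s\le1/g$. Hence

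$$\operatorname{tr}P^*\le k,\qquad \|P^*\|_F^2\le k+n/s .$$

Moreover, $\mathcal E(P^*)\le2b$ by (2). With $R=b+\rho k^2+\nu$, Lemma 2 and (3) give $\hat{\mathcal E}(P^*)\le CR$.

**The selected matrix.** Take $m=\lceil\sqrt{R/\rho}\,\rceil$. Then $\max(k,n/s)\le m\le2n$. By Step 3,

$$\hat{\mathcal E}(P_m)+\rho m\|P_m\|_F^2\le CR+2\rho m^2\le CR .$$

Since $\hat{\mathcal E}(P_m)\ge-C\nu$, we get $\|P_m\|_F^2\le Cm$. Thus $\hat{\mathcal E}(P_m)+\rho\|P_m\|_F^4\le CR$. Step 4 and (3) now give

$$\mathcal E(\hat P)+\rho\|\hat P\|_F^4\le CR.\tag{4}$$

**The error.** Jensen's inequality gives $\|\Theta-P\Theta\|_F^2\le2\mathcal E(P)$. Since $\|P\|\le1$ and $\Theta$ is symmetric, $\|\Theta-P\Theta P^\top\|_F^2\le8\mathcal E(P)$. Also $\|\Theta-\mathbb EA\|_F^2\le n\rho^2\le\nu$. Finally, $\hat\Theta$ and $\Theta$ have entries in $[0,\rho]$, so

$$|\hat\Theta_{ij}-\Theta_{ij}|\le\big|(\hat P(\mathbb EA)\hat P^\top-\Theta)_{ij}\big|+\min\{|(\hat PE\hat P^\top)_{ij}|,\rho\}.$$

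Square and sum. Lemma 1(c) and (4) give $\|\hat\Theta-\Theta\|_F^2\le CR$, which is (1).

### 2.5 The rates

With probability at least $1-1/n$, we have $\|A-\Theta\|\le\lambda/2$ for $\lambda=C\sqrt{n\rho}$ [KV, Appendix D]. On this event, discarding the singular values of $A$ below $\lambda$ gives squared Frobenius error at most

$$C\min_B\{\|\Theta-B\|_F^2+n\rho\operatorname{rank}B\}$$

by [X]. Clip this estimator to $[0,\rho]$. For both estimators, the exceptional events then add only $O(1/n)$ to the risk.

Over $\mathcal B_k$, the two estimators have risks at most $Ck/(n\rho)$ and $C\{k^2/(n^2\rho)+\sqrt{\log n}/(\rho\sqrt n)\}$. Both risks are also at most $1$.

Over $\mathcal H_\alpha$, expand $W$ in a Taylor polynomial in its first variable on each of $k$ equal intervals. This gives a matrix of rank at most $(p+1)k$ with entrywise error $C\rho k^{-\alpha}$. So USVT has risk at most $C(n\rho)^{-2\alpha/(2\alpha+1)}$. For $\alpha\ge1/2$ this is at most $C/(\rho\sqrt n)$, and we are done.

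For $\alpha<1/2$, we have $b_k\le Cn^2\rho^2k^{-2\alpha}$. Taking $k=\lceil(n^2\rho)^{1/(2\alpha+2)}\rceil$ in (1) gives the remaining bound. ∎

**Remark (cut distance).** Either estimator can be projected onto the convex set $\{X:\|X-A\|\le\lambda/2\}$ with one singular value decomposition. On the event above, this does not increase the Frobenius error. The projection is always within $C\sqrt{\rho/n}$ of $A$ in normalized cut norm. So it also inherits the cut-distance optimality of $A$ proved in [KV].

## 3. Proof of Theorem 2

In the planted partition prior of [LG, CMSW], only a $1/k$ fraction of the pairs carries signal. We spread the signal over all pairs with a Hadamard matrix. Random vertex signs then make the cumulants tractable.

### 3.1 The prior

Let $Q\in\{\pm1\}^{q\times q}$ be symmetric. Let the $z_i$ be i.i.d. uniform on $[q]$. Independently, let the $w_i\in[-1,1]$ be i.i.d. and symmetric about zero, with $\gamma=\mathbb Ew_1^2>0$. For $0<\varepsilon\le1/4$, set

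$$X_{ij}=w_iw_jQ_{z_iz_j},\qquad\Theta_{ij}=\rho\big(\tfrac12+\varepsilon X_{ij}\big).\tag{5}$$

If $w_i=\pm1$, then $\Theta$ has at most $2q$ blocks.

For the Hölder class, fix a smooth function $\varphi$ compactly supported in $(0,1)$, with $\varphi(1-u)=-\varphi(u)$ and $\max\varphi=1$. Put

$$W(x,y)=\tfrac12+\varepsilon\sum_{a,b\in[q]}Q_{ab}\,\varphi(qx-a+1)\,\varphi(qy-b+1).\tag{6}$$

The summands have disjoint supports, so the derivatives of order $j\ge1$ are $O(\varepsilon q^j)$. Thus $W$ satisfies the Hölder conditions whenever $\varepsilon\le cq^{-\alpha}$. This uses only $|Q_{ab}|\le1$. With i.i.d. uniform $\xi_i$, the graphon (6) produces exactly (5), with $\gamma=\int\varphi^2$.

### 3.2 The computational bound

**Proposition 3.** Let $q$ be a power of two, and let $Q$ be the symmetric Sylvester–Hadamard matrix, so that $\|Q\|=\sqrt q$. Suppose

$$(D+1)^6q^2\le n/2,\qquad\varepsilon^2\le\frac{q}{32n\rho}.$$

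Then every degree-$D$ estimator has $\mathbb E\ell\ge\gamma^2\varepsilon^2/2$ under (5).

We use the following theorem of Schramm and Wein [SW], restated in [LG, Proposition 1]. Suppose the variables $A_e$ are conditionally independent Bernoulli variables with random means $\Theta_e\in[\tau_0,\tau_1]\subset(0,1)$. Let $x$ be a function of $\Theta$. Then every polynomial $f$ of degree at most $D$ satisfies

$$\mathbb E(f(A)-x)^2\ge\mathbb Ex^2-\sum_{|S|\le D}\frac{\kappa(x,(\Theta_e)_{e\in S})^2}{(\tau_0(1-\tau_1))^{|S|}},\tag{7}$$

where $S$ ranges over sets of indices and $\kappa$ is the joint cumulant.

Below, multigraphs have no loops or isolated vertices. A multigraph is *even* if all its degrees are even. Write $X^F=\prod_{e\in F}X_e$ and $\kappa(F)=\kappa((X_e)_{e\in F})$. By symmetry of the $w_i$, we have $\mathbb EX^F=0$ unless $F$ is even.

**Lemma 4.** If $F$ is even, with $m$ edges, $v$ vertices and $c_F$ components, then $|\mathbb EX^F|\le q^{m/2-(v-c_F)}$.

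This is a case of the graph-sum bounds in [MS]. We give a direct proof.

*Proof.* Components are independent, so assume $F$ is connected. The factor coming from the $w_i$ is at most $1$ in absolute value.

Take an Euler circuit $i_1,\dots,i_m$, with indices read cyclically. The sum of $\prod_{ij\in F}Q_{z_iz_j}$ over all labelings of the $v$ vertices equals

$$\sum_{a\in[q]^m}\ \prod_{t=1}^mQ_{a_ta_{t+1}}\prod_{t<t':\,i_t=i_{t'}}\mathbf 1\{a_t=a_{t'}\}.$$

Write each indicator as $\mathbb E[\zeta(a_t)\zeta(a_{t'})]$, using a separate independent uniform $\zeta\in\{\pm1\}^q$ for each one. The sum becomes $\mathbb E\operatorname{tr}(\Delta_1Q\cdots\Delta_mQ)$, where the $\Delta_t$ are diagonal sign matrices. Its absolute value is at most $q\|Q\|^m=q^{1+m/2}$. Divide by $q^v$. ∎

**Lemma 5.** The cumulant $\kappa(F)$ vanishes unless $F$ is connected and even. In that case, with $h=m-v\ge0$,

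$$|\kappa(F)|\le m^{2h}q^{h+1-m/2}.$$

*Proof.* A cumulant vanishes if its arguments split into two independent families. This handles disconnected $F$. In general,

$$\kappa(F)=\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{J\in\pi}\mathbb EX^J,$$

where $\pi$ ranges over partitions of the edges. A term vanishes unless every part is even, which forces $F$ to be even.

Spanning forests of the parts together connect $F$, so $\sum_{J\in\pi}(v_J-c_J)\ge v-1$. By Lemma 4, each product has absolute value at most $q^{m/2-v+1}=q^{h+1-m/2}$.

In a nonzero term, the two edges at a vertex of degree two lie in the same part. If $h=0$, then $F$ is a cycle, and only the trivial partition contributes.

If $h\ge1$, cut $F$ at its vertices of degree at least four. This splits the edges into $t$ paths, possibly closed, each contained in a single part. Their number satisfies

$$t=\tfrac12\sum_{\deg i\ge4}\deg i\le\sum_i(\deg i-2)=2h .$$

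The sum of the weights $(|\pi|-1)!$ is at most the number of ordered partitions of $t$ objects. This is at most $t^t\le m^{2h}$. ∎

*Proof of Proposition 3.* Apply (7) with $x=X_{12}$, $\tau_0=\rho/4$ and $\tau_1=3/4$. Let $F$ be the edge set $S$ together with one extra copy of the edge $12$. By multilinearity of cumulants, the subtracted sum is at most $\sum_F\Lambda^{m-1}\kappa(F)^2$, where $\Lambda=16\rho\varepsilon^2$.

We count the connected even $F$ with given $m$ and $h$. Encode $F$ by an Euler circuit beginning with $1,2$. At $h$ positions the circuit repeats an earlier vertex, and at $m-h-2$ positions after the first two it visits a new one. So there are at most $m^{2h}n^{m-h-2}$ such $F$. Lemma 5 gives

$$\sum_F\Lambda^{m-1}\kappa(F)^2\le\frac qn\sum_{m=2}^{D+1}\Big(\frac{n\Lambda}q\Big)^{m-1}\sum_{h\ge0}\Big(\frac{m^6q^2}n\Big)^h\le\frac{2q}n .$$

The same argument applies to every pair of vertices. Since $\mathbb EX_{12}^2=\gamma^2$ and $q\le\sqrt n$,

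$$\mathbb E\ell\ge(1-1/n)\,\varepsilon^2(\gamma^2-2q/n)\ge\gamma^2\varepsilon^2/2 .\qquad∎$$

### 3.3 The statistical bound

The remaining term comes from a standard Assouad-type argument.

**Lemma 6.** In (5), let the entries $Q_{ab}$, $a\le b$, be independent uniform signs. If $q\le n$ and $\varepsilon^2\le q^2/(1024n^2\rho)$, then every estimator has $\mathbb E\ell\ge c\gamma^2\varepsilon^2$.

*Proof.* Reveal $z$, $w$ and all of $Q$ except the sign $Q_{z_1z_2}$. Let $J$ be the number of vertex pairs with the same unordered labels as the pair $12$. Then $\mathbb EJ\le(1+n/q)^2\le4n^2/q^2$. So $J\le8n^2/q^2$ with probability at least $1/2$, independently of $w$.

On this event, the Kullback–Leibler divergence between the two conditional laws of $A$ is at most $64\rho\varepsilon^2J\le1/2$. By Pinsker's inequality, any guess of the sign is wrong with probability at least $1/4$. A wrong sign costs at least $w_1^2w_2^2$ in squared error for $X_{12}$. The mean squared error is therefore at least $\gamma^2/8$. ∎

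### 3.4 Choice of parameters

Put $q_D=\sqrt{n/2}/(D+1)^3$. Then $q_D\ge1$ and $q_D\asymp\sqrt n/D^3$.

*Block models.* In Proposition 3, take the largest power of two $q\le\min(k/2,q_D)$ and $\varepsilon^2=c\min\{1,q/(n\rho)\}$. In Lemma 6, take $q=\lfloor k/2\rfloor$ and $\varepsilon^2=c\min\{1,q^2/(n^2\rho)\}$.

*Hölder graphons.* In Proposition 3, take the largest power of two $q\le\min\{(n\rho)^{1/(2\alpha+1)},q_D\}$ and $\varepsilon^2=cq/(n\rho)$. In Lemma 6, take $q=\lfloor(n^2\rho)^{1/(2\alpha+2)}\rfloor$ and $\varepsilon^2=cq^2/(n^2\rho)$. Both choices satisfy $\varepsilon^2\le cq^{-2\alpha}$, so (6) is admissible.

For each class, the larger of the two bounds is at least $c\,\psi_{D^{-3}}$. ∎

## 4. Proof of Theorem 3

A single hidden clique contributes only about $1/n$ to the loss. We add $T-1$ further copies of the hidden structure on new vertices and shuffle the vertices. The estimator cannot tell which copy came from the input, so that copy receives at most a $1/T$ share of its expected error. Padding with extra cliques was used in [KVWX] to prove hardness of exactly recovering a planted partial coloring.

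Let $S$ denote the planted clique. We may assume that estimators take values in $[0,1]$.

**Lemma 7.** Let $N^{1/3}\le K=o(\sqrt N)$. Suppose a polynomial-time algorithm outputs a list of vectors in $\mathbb R^N$. Suppose that under the planted law, with probability $1-o(1)$, some listed vector $w$ satisfies

$$\|w-a\mathbf 1_{S'}\|^2\le a^2|S'|/16$$

for some $a\ne0$ and some $S'\subseteq S$ with $|S'|\ge K/3$. Then the planted clique conjecture is false.

*Proof.* For each listed vector, let $U$ index its $K$ largest coordinates in absolute value.

For the vector in the hypothesis, call a coordinate *bad* if its error is at least $|a|/2$. There are at most $|S'|/4$ bad coordinates. Either $U$ contains all good coordinates in $S'$, or every element of $U$ is bad or lies in $S'$. In both cases $|U\cap S|\ge K/4$.

By Hoeffding's inequality and a union bound, with probability $1-o(1)$ every set of $u\le K$ vertices in $G(N,1/2)$ spans $\frac12\binom u2+O(K^{3/2}\sqrt{\log N})$ edges. After planting, a $K$-set $U$ therefore spans

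$$\tfrac12\tbinom K2+\tfrac12\tbinom{|U\cap S|}2+o(K^2)$$

edges. Declare "planted" if some listed $U$ spans more than $\frac12\binom K2+K^2/100$ edges. Both error probabilities tend to zero. ∎

### 4.1 Block models

Suppose an efficient estimator has risk $o(\psi_1(\mathcal B_k))$. By Lemma 6, its risk is at least $ck^2/n^2$. So the term $k^2/n^2$ is negligible in $\psi_1$, and the risk is at most $\delta_n\min(k,\sqrt n)/n$ for some $\delta_n\to0$.

Put $n=2N$. Choose $K$ with $N^{1/3}\le K=o(\sqrt N)$ and $\delta_nN=o(K^2)$. Let $T=\min(k-1,\lfloor\sqrt N\rfloor)$.

Add $N$ vertices to the input graph and plant $T-1$ disjoint $K$-cliques on them. Decide all other new pairs by fair coins. Permute the vertices uniformly at random and run the estimator.

Under the planted law, the cliques $(S_1,\dots,S_T)$ form a uniformly random tuple of disjoint $K$-sets, where $S_1$ is the image of $S$. Given this tuple, the graph follows our model with $\Theta=1$ inside the cliques and $\Theta=1/2$ elsewhere. This matrix lies in $\mathcal B_k$ and does not depend on the order of the cliques. By exchangeability,

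$$\mathbb E\sum_{i\in S_1}\|\hat\Theta_{i\cdot}-\Theta_{i\cdot}\|^2\le\frac{\delta_n\,n\min(k,\sqrt n)}T+K=o(K^2).$$

The term $K$ accounts for the diagonal.

So with probability $1-o(1)$, some row of $\hat\Theta-\frac12$ is within squared distance $o(K)$ of $\frac12\mathbf 1_{S_1}$. Undo the permutation, restrict all rows to the original vertices, and apply Lemma 7. ∎

### 4.2 Hölder graphons

We first spread the clique signal over many entries of small size. The Gaussian conversion and the rotation below follow ideas of [MW, BBH]. Real arithmetic and sampling are carried out to sufficiently high polynomial precision, which changes the law of the final graph by $o(1)$.

Suppose the risk is $O(n^{-\frac{2\alpha+1}{2\alpha+2}-2\eta})$. We may assume $0<\eta<1/(2\alpha+2)$. Set $K=\lfloor\sqrt N/\log N\rfloor$ and $\mu=1/\log N$. Choose a power of two $g$ and an integer $T$ by

$$g=N^{\frac\alpha{2\alpha+2}+\eta+o(1)},\qquad T=\Big\lfloor\frac N{2gK}\Big\rfloor=N^{\frac1{2\alpha+2}-\eta+o(1)} .$$

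Take two disjoint vertex sets of size $N'=g\lfloor N/(2g)\rfloor$, called rows and columns. Divide each into groups of size $g$. Let $x$ and $y$ be the indicator vectors of $S$ in the two sets.

Call $(x,y)$ *regular* if each vector has at least $K/3$ ones and every group contains at most $\log N$ ones. By hypergeometric tail bounds, this fails with probability $N^{-\omega(1)}$.

**Gaussian conversion.** Let $\phi$ and $\Phi$ be the standard normal density and distribution function. Let $f_1$ be the $\mathcal N(\mu,1)$ density conditioned on $\{t:e^{\mu t-\mu^2/2}\le3/2\}$. This event has probability $1-N^{-\omega(1)}$, so $f_0=2\phi-f_1$ is a density. Both densities can be sampled by rejection from $\phi$.

In the row–column adjacency matrix, replace ones by independent draws from $f_1$ and zeros by independent draws from $f_0$. A fair coin becomes exactly $\mathcal N(0,1)$. So, given $S$, the result is within total variation $o(1)$ of $\mu xy^\top+Z$, where $Z$ has i.i.d. standard normal entries. We analyze this ideal law.

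**Rotation.** Let $H$ be block diagonal, with a normalized symmetric Hadamard matrix on each group. Multiplying by $H$ on both sides preserves the law of $Z$ and changes the signal to

$$X_1=\mu(Hx)(Hy)^\top .$$

This matrix has at most $gK$ nonzero rows and at most $gK$ nonzero columns. In the regular case, $\|X_1\|_F^2\ge\mu^2K^2/9=N^{1-o(1)}$. Also, the entries of $\sqrt g\,Hx$ and $\sqrt g\,Hy$ are then integers of absolute value at most $\log N$.

**Padding.** Extend the matrix to size $N\times N$ with fresh standard normal entries. Sample $T-1$ independent copies of $(x,y)$ and form the corresponding signals $X_2,\dots,X_T$. Add their nonzero submatrices on disjoint sets of new rows and new columns. There is room because $TgK\le N/2$.

Form a graph on the $n=2N$ rows and columns. Join a row to a column when their entry is positive, and use fair coins for all other pairs. Permute the vertices uniformly and run the estimator.

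Viewed as symmetric $n\times n$ matrices, the signals are exchangeable and have disjoint vertex supports. Given the signals, the graph follows our model with $\Theta=\Phi(X)$ entrywise, where $X=\sum_tX_t$.

With probability $1-o(1)$, all $T$ copies are regular. Then $\Theta$ is block constant with $k\le CT\log N$ blocks, and

$$\max_{i,j}|\Theta_{ij}-\tfrac12|\le\frac{\log N}g=o(k^{-\alpha}).$$

Hence $\Theta\in\mathcal H_\alpha$. Indeed, use (6) with $q=k$ and $Q\in[-1,1]^{k\times k}$, and place each $\xi_i$ at a point where the bump of its block equals $1$.

**Decoding.** Clip $\hat\Theta$ to $[1/4,3/4]$ and apply $\Phi^{-1}$ to obtain $\hat X$. On the event that all copies are regular, $|\hat X_{ij}-X_{ij}|\le C|\hat\Theta_{ij}-\Theta_{ij}|$. This event is symmetric in the copies. So, on this event, the expected squared error in the nonzero rows of $X_1$ is at most

$$CN^{1+\frac1{2\alpha+2}-2\eta}/T+CgK=N^{1-\Omega(1)} .$$

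This is negligible compared with $\|X_1\|_F^2\ge N^{1-o(1)}$. Therefore, with probability $1-o(1)$, some nonzero row $\mu(Hx)_iHy$ of $X_1$ is estimated with relative error $o(1)$.

Undo the permutation, restrict each row of $\hat X$ to the original columns, multiply it by $H$, and pad with zeros. One of the resulting vectors approximates a nonzero multiple of $y$ with relative error $o(1)$. Lemma 7 completes the proof. ∎
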